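# Hyperbolic 3-manifold groups and minimal surface groups of smooth diffeomorphisms of the interval

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal D$ be the group of $C^\infty$ diffeomorphisms of $\mathbb R$ that are the identity outside $(0,1)$. We say that homomorphisms from a finitely generated group to $\mathcal D$ can be chosen *arbitrarily small* if the generators can be sent into any given $C^\infty$-neighbourhood of the identity.

Baik, Kim and Koberda [BKK1] observed that closed surface groups embed in $\mathcal D$. Marquis and Souto [MS] found arbitrarily small embeddings whose action on $(0,1)$ has no global fixed point, has a dense orbit, and has only countably many points with nontrivial stabiliser. They asked whether groups such as that of a fibred hyperbolic 3-manifold, say with $H_1=\mathbb Z$, can embed in $\mathcal D$.

The best results I know in these directions are the following.

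* Surface groups embed in the group of real-analytic germs at a point [CCGS]. This does not give an action on an interval.
* Closed hyperbolic 3-manifold groups virtually embed in right-angled Artin groups [A]. So they virtually act faithfully by $C^\infty$ diffeomorphisms of the noncompact line [BKK1], and by $C^1$ diffeomorphisms of $[0,1]$ [FF]. This route fails for $C^2$ actions on $[0,1]$ [BKK2, KK].
* These groups have no faithful piecewise linear actions on the circle [DEKK]. If the manifold fibres with homologically hyperbolic monodromy, all sufficiently small $C^1$ actions are abelian [BKKT].

To my knowledge, no closed hyperbolic 3-manifold group was known to act faithfully on a compact interval even by $C^2$ diffeomorphisms. We prove two theorems. An action is *minimal* if every orbit is dense.

**Theorem A.** *There is a closed orientable hyperbolic 3-manifold $M$ such that $\pi_1M$ has arbitrarily small embeddings in $\mathcal D$ acting minimally on $(0,1)$. The same holds for every finite cover of $M$. In particular, by [A], $M$ can be taken to fibre over the circle.*

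**Theorem B.** *The fundamental group of every closed orientable surface of genus at least $2$ has arbitrarily small embeddings in $\mathcal D$ whose action on $(0,1)$ is minimal and real-analytic.*

In Theorem B every nontrivial element has isolated fixed points in $(0,1)$. So it contains the main theorem of [MS], and adds minimality and analyticity. Theorem A answers the question of [MS] without the suggested restriction $H_1=\mathbb Z$, which we do not address. We make no claim about stabilisers in Theorem A.

For Theorem A we build $M$ as a double. We fold an infinite cyclic cover in half and cap off the remaining end. This maps arbitrarily large parts of the cover $\pi_1$-injectively to groups of deficiency two. Those groups have enough finitely supported cocycles for a version of the perturbation argument of [MS].

We write $[g,h]=ghg^{-1}h^{-1}$. Cocycles satisfy $\delta(gh)=\delta(g)+g\delta(h)$.

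## 2. Small actions from cocycles

For a group $G$, put $K_0=G$ and
$$K_{j+1}=\{g\in K_j:\ \delta(g)=0\text{ for every cocycle }\delta:G\to\mathbb R[G/K_j]\}.$$
Such a cocycle restricts to a $G$-equivariant homomorphism on $K_j$. So $K_{j+1}$ is normal and contains $[K_j,K_j]$. This is essentially Harvey's torsion-free derived series [CH]. For a free group it is the derived series, by the Magnus embedding.

**Proposition 1.** *Let $G$ be finitely presented with $\bigcap K_j=1$. For each $g\ne1$ there are arbitrarily small homomorphisms $G\to\mathrm{Diff}_c^\infty(0,1)$ that do not kill $g$.*

*Proof.* We prove the following by induction on $j$. For every $\ell$, there are arbitrarily small $\rho$ and open intervals $I$ such that each element of length at most $\ell$ fixes $I$ pointwise if it lies in $K_j$, and moves $I$ off itself otherwise. For $j=0$ take the trivial action.

Assume the statement for $j$ and fix $\ell$. Cocycles into $\mathbb R[G/K_j]$ form a vector space closed under right multiplication by $G/K_j$. So we can choose one cocycle $\delta$ such that $\delta(g)$ has nonzero coefficient at the identity for every $g\in K_j\setminus K_{j+1}$ of length at most $\ell$.

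Take $(\rho,I)$ for $j$ and a much larger length $2\ell'$. Let $f^u$ be a nontrivial flow compactly supported in $I$. For $\gamma$ in the $\ell'$-ball of $G/K_j$, choose a representative $\tilde\gamma$ of length at most $\ell'$, and put $f_\gamma^u=\rho(\tilde\gamma)f^u\rho(\tilde\gamma)^{-1}$. These flows do not depend on the representatives, and they are supported in pairwise disjoint translates of $I$.

For $\xi=\sum\xi_\gamma\gamma$ supported in this ball, let $F(\xi)=\prod f_\gamma^{\xi_\gamma}$. Then $F(\xi+\xi')=F(\xi)F(\xi')$. For a generator $s$, we have $\rho(s)F(\xi)\rho(s)^{-1}=F(s\xi)$ whenever $\xi$ is supported in the $(\ell'-1)$-ball. For small $\epsilon>0$, define on generators
$$\rho'(s)=F(\epsilon\delta(s))\rho(s).$$
If $\ell'$ is large enough, the same formula holds for all relators and all words of length at most $\ell$. Thus $\rho'$ is a homomorphism, as small as we wish.

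Consider elements of length at most $\ell$. Those outside $K_j$ still move $I$ off itself, and those in $K_{j+1}$ fix it pointwise. The others act on $I$ by nonzero times of $f^u$. Shrink $I$ around a point moved by the flow. ∎

## 3. A criterion for $\bigcap K_j=1$

We use two standard facts about a poly-(torsion-free abelian), or PTFA, group $\Lambda$; see [CH].

* $\mathbb Z\Lambda$ is an Ore domain.
* (Strebel [S].) A map of free $\mathbb Z\Lambda$-modules is injective if it is injective after applying $\otimes_{\mathbb Z\Lambda}\mathbb Z$.

**Proposition 2.** *Let $G=\langle x_0,\dots,x_{m+1}\mid r_2,\dots,r_{m+1}\rangle$, where $r_k$ is a word in $x_0,\dots,x_k$ that involves $x_k$ and has all exponent sums zero. Suppose that:*

*(a) the occurrences of $x_k^{\pm1}$ in $r_k$ contribute pairwise distinct monomials to the abelianised Fox derivative $\partial r_k/\partial x_k$;*

*(b) the $m\times m$ minors of the abelianised Fox matrix have no common factor in $\mathbb C[G_{ab}]$.*

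*Then $\bigcap K_j=1$.*

*Proof.* Choose an epimorphism $\psi:G\to\mathbb Z$ that separates the monomials in (a) for each $k$. Let $N=\ker\psi$, and choose $t$ with $\psi(t)=1$.

Consider the infinite cyclic cover of the presentation complex. Each lift of $r_k$ passes exactly once over its highest $x_k$-edge and exactly once over its lowest. So these cells cancel against all but finitely many $x_k$-edges. By induction on $k$, the cover is homotopy equivalent to a graph, and $N$ is free.

Hence the derived subgroups $G^{(j)}$ have trivial intersection, and each $G/G^{(j)}$ is PTFA. We show that $K_j=G^{(j)}$. This holds for $j=1$, since $G_{ab}$ is free abelian. Assume it for some $j\ge1$, and put
$$K=K_j,\qquad \Gamma=G/K,\qquad \Gamma_0=N/K.$$
Let $D$ be the skew field of fractions of $\mathbb Z\Gamma_0$. Inverting $\mathbb Z\Gamma_0\setminus0$ in $\mathbb Z\Gamma$ gives a skew Laurent ring $R=D[t^{\pm1}]$. Let $J$ be the $m\times(m+2)$ Fox matrix over $\mathbb Z\Gamma$.

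*Claim: $J:R^{m+2}\to R^m$, acting on columns, is onto.*

Let $J_0$ be the triangular submatrix with columns $x_2,\dots,x_{m+1}$. By (a), its diagonal entries are Laurent polynomials in $t$ whose top and bottom coefficients are units. By polynomial division, the right module
$$E=(\mathbb Z\Gamma)^m/J_0(\mathbb Z\Gamma)^m$$
is free of some finite rank $w$ over $\mathbb Z\Gamma_0$. Let $E'\subset E$ be the image of $J$.

Use bars for the same objects with $\Gamma$ replaced by $G_{ab}$. By (b), the maximal minors of $\bar J$ generate the unit ideal of the principal ideal domain $\bar D[t^{\pm1}]$. So $\bar J$ is onto over that ring. Therefore $E'$ contains $w$ elements whose images in $\bar E$ are independent over $\mathbb Z\bar\Gamma_0$. By Strebel's theorem for $\Lambda=[\Gamma,\Gamma]$, these elements are independent over $\mathbb Z\Gamma_0$. They therefore span $E\otimes D$, which proves the claim.

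So $J$ has a right inverse over $R$, and the left module $\mathcal A=R^{m+2}/R^mJ$ of rows is projective.

Let $g\in K_{j+1}$, with Fox gradient $\nabla g$. A linear functional on $\mathcal A$ is a column $z$ with $Jz=0$. After clearing denominators on the right, $z$ defines a cocycle $G\to\mathbb Z\Gamma$, so $\nabla g\cdot z=0$. By projectivity, $\nabla g=0$ in $\mathcal A$.

Thus the class of $g$ in $K/[K,K]$ is killed by a nonzero element of $\mathbb Z\Gamma_0$. Since $N$ is free, $K/[K,K]$ is the first homology of a $\Gamma_0$-cover of a graph, so it embeds in a free $\mathbb Z\Gamma_0$-module. Hence $g\in[K,K]$. ∎

## 4. A building block

Let $f:\mathbb R/\mathbb Z\to\mathbb R$ be a Morse function with exactly two critical points, with values $-1/2$ and $5/2$. In $\mathbb R^2/\mathbb Z^2$, let $\alpha$ and $\beta$ be the graphs of $0$ and $f$. They cross six times. Their complement consists of two bigons, two quadrilaterals and two hexagons.

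Remove a disc from each bigon and each hexagon, and call the result $T_0$. Glue on another four-holed torus to get a closed oriented surface $\Sigma$ of genus $5$. Define
$$C=\Sigma\times[0,1]\ \cup\ (\text{2-handles along }\alpha\times0\text{ and }\beta\times1).$$
Its boundary consists of two surfaces $H^-,H^+$ of genus $4$. Let $U\subset C$ be the union of $T_0\times[0,1]$ and the handles. Then $R^\pm=U\cap H^\pm$ is an essential four-holed sphere in $H^\pm$.

The surface $R^-$ is $T_0$ cut along $\alpha$ and capped by two discs. Cutting divides $\beta$ into two parallel rising arcs, a cap, two parallel falling arcs and a cup. Collapse the two discs and the rising band to a base point. The cap, the falling band and the cup become a basis $b,c,d$ of $\pi_1R^-$. The boundary curves are $b,d$ in the bigons and $cb^{-1},cd^{-1}$ in the hexagons.

Let $x$ record an upward crossing of $\alpha$. Reading along $\beta$ gives
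$$\pi_1C=\langle\pi_1H^-,x\mid r\rangle,\qquad r=x^3\,b\,x^{-1}c\,x^{-1}c\,x^{-1}d.\tag{1}$$
Since $d$ occurs once in $r$, the space $U$ is homotopy equivalent to a rose with petals $x,b,c$. Also $C\simeq H^-\cup_{R^-}U$.

The map $(s,u)\mapsto(s,f(s)-u)$ exchanges $\alpha$ and $\beta$. So the same description holds starting from $H^+$, with $b,d$ again the curves in the bigons.

**Lemma 3.** *The manifold $C$ is aspherical, $\pi_1C$ contains no $\mathbb Z^2$, and each $\pi_1H^\pm$ is a malnormal subgroup of $\pi_1C$. There are essential simple closed curves $\omega^\pm\subset H^\pm$ such that every loop in $H^\pm$ that is homotopic in $C$ into $H^\mp$ can be homotoped in $H^\pm$ off $\omega^\pm$.*

*Proof.* We have $d^{-1}=x(x^2bx^{-1}cx^{-1}c)x^{-1}$. So the Stallings graph of $\langle b,c,d\rangle\le F(x,b,c)$ is a rose with petals $b,c$, joined by an edge $x$ to a cycle labelled $x^2bx^{-1}cx^{-1}c$. This graph is folded and has rank three. Hence $R^-$ is $\pi_1$-injective in $U$, and $C$ is aspherical.

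A cyclically reduced closed path either stays in the rose or goes round the cycle. In the second case it cyclically contains $(xbx^{-1})^{\pm1}$, which can be read in only one place in the graph. So a nontrivial cyclically reduced word labels at most one closed path. This says that $\pi_1R^-$ is malnormal in $\pi_1U$.

In the Bass–Serre tree of $\pi_1H^-*_{\pi_1R^-}\pi_1U$, two distinct edges at a $U$-vertex therefore have trivial common stabiliser. This gives malnormality of $\pi_1H^-$ and excludes $\mathbb Z^2$. The statement for $H^+$ follows by symmetry.

Finally, $C$ is irreducible, has incompressible boundary, and is not a product. So its characteristic submanifold meets each $H^\pm$ in a proper essential subsurface. Every essential singular annulus can be homotoped into the characteristic submanifold [JS]. Take $\omega^\pm$ disjoint from that subsurface. ∎

**Cohomology of the block.** We use rational coefficients. The classes $\alpha,\beta,b,d\in H_1(\Sigma)$ have zero pairwise intersection numbers. They are independent, because $H_1(T_0)$ injects and $\beta\equiv b+2c+d$ modulo $\alpha$.

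Extend them to a symplectic basis. This gives a Lagrangian $\mathcal L\subset H^1(\Sigma)$ that contains the Poincaré duals $\alpha^*,\beta^*$, and on which evaluation at $b$ and at $d$ are independent functionals. Its elements vanish on $\alpha$ and $\beta$, so $\mathcal L\subset H^1(C)$.

The restrictions of $\mathcal L$ to $H^-$ and $H^+$ are the four-dimensional Lagrangians
$$L^-=\mathcal L/\alpha^*,\qquad L^+=\mathcal L/\beta^*.$$
Put $\nu^-=\beta^*|_{H^-}$ and $\nu^+=\alpha^*|_{H^+}$. These are nonzero and lie in the planes
$$\Pi^\pm=\{a\in L^\pm:a(b)=a(d)=0\}.$$
On $\mathcal L$ we have $a(b)+2a(c)+a(d)=0$. So the functional
$$\lambda(a)=a(b)+a(c)=\tfrac12\big(a(b)-a(d)\big)$$
descends to $L^+$ and vanishes on $\Pi^+$.

For a subspace $V\subset L^-$, let $V^\to\subset L^+$ be the image of its preimage in $\mathcal L$. Then $(L^-)^\to=L^+$ and $(\Pi^-)^\to=\Pi^+$. If $\nu^-\notin V$, then $\dim V^\to=\dim V+1$.

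## 5. The manifold

Glue seven copies of $C$ in a row to form an oriented manifold $C_1\cup\dots\cup C_7$, and let $M$ be its double. Repeated reflection gives an infinite cyclic cover $Y=\bigcup_{k\in\mathbb Z}C_k$ of $M$.

Put $H_k=C_k\cap C_{k+1}$, and let $Y_{[i,j]}$ be the part between $H_i$ and $H_j$. Then $Y$ is symmetric about each $H_{7j}$. In every block, reflected or not, the sign $-$ now refers to the left side and $+$ to the right. We choose the six gluing maps in two stages.

### Their action on cohomology

Each gluing will identify $L_k^+$ with $L_{k+1}^-$. The mapping class group surjects onto $\mathrm{Sp}_8(\mathbb Z)$. So such gluings exist, and the identification can be altered by any element of $\mathrm{SL}_4(\mathbb Z)$. That group is Zariski dense in $\mathrm{SL}_4$. Choosing the gluings from left to right, we may therefore impose the following general position conditions.

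First, for $1\le k\le6$, and hence whenever $7\nmid k$, require
$$\Pi_k^+\cap\Pi_{k+1}^-=0.\tag{2}$$

Second, put $V_0=0$ and $V_k=V_{k-1}^\to$, and require $\nu_{k+1}^-\notin V_k$ for $k=1,2,3$. Then $V_4=L_4^+$. So there is an integral class $\varepsilon$ on $Y_{[0,4]}$ that vanishes on $H_0$ and restricts on $H_4$ to an element of $\Pi_5^-\setminus\mathbb Q\nu_5^-$.

Third, put $W_4=\mathbb Q\,\varepsilon|_{H_4}$ and $W_k=W_{k-1}^\to$. Then $W_5=\Pi_5^+$, and $\dim W_6=3$ by (2). The subspace $W_6\cap\ker\lambda_6$ is a plane containing $\nu_6^+$. Require
$$\nu_7^-\notin W_6,\qquad (W_6\cap\ker\lambda_6)\cap\Pi_7^-=0.\tag{3}$$
Then $W_k=L_k^+$ for all $k\ge7$.

For $n\ge4$, let $Q_n$ be the pushout of
$$\langle e\rangle\cong\mathbb Z\ \xleftarrow{\ \varepsilon\ }\ \pi_1H_4\ \longrightarrow\ \pi_1Y_{[4,n]}.$$
Then $Q_k=\langle Q_{k-1},x_k\mid r_k\rangle$, where $r_k$ has the form (1) for certain words $b_k,c_k,d_k$ in the earlier generators. Since $\varepsilon$ kills $b_5,c_5,d_5$, the relator $r_5$ is trivial. Thus
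$$Q_5=F(e,x_5),\qquad Q_n=\langle e,x_5,\dots,x_n\mid r_6,\dots,r_n\rangle.\tag{4}$$

By induction, $H_1(Q_k;\mathbb Z)$ is free on these generators, and the image of $H^1(Q_k)$ in $H^1(H_k)$ is $W_k$. Indeed, $W_{k-1}\subset L_k^-$ annihilates $b_kc_k^2d_k$, so $r_k$ has zero exponent sums. By (2), (3) and the choice of $\mathcal L$,
$$b_k,d_k,\text{ and hence also }b_k,c_k,\text{ are independent in }H_1(Q_{k-1})\quad(k\ge6).\tag{5}$$

### Adjustment by the Torelli group

Everything above is unchanged if we compose the gluings with maps acting trivially on homology.

**Lemma 4.** *Let $H$ be a closed orientable surface of genus $4$. Let $\rho$ map $\pi_1H$ to a free group with nonabelian image, and let $\mathcal F\subset\pi_1H\setminus1$ be finite. There is a homologically trivial automorphism $h$ such that $\rho h$ kills no element of $\mathcal F$.*

*Proof.* After a further quotient, we may assume that $\rho$ maps onto $F_2$. Cut $H$ along separating curves into four one-holed tori and two pairs of pants.

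The group $\pi_1H$ is fully residually free, and free groups are discriminated by their retractions onto $F_2$. So some epimorphism $\rho_0:\pi_1H\to F_2$ is nonabelian on each of the six pieces. These have rank two, so $\rho_0$ is injective on each.

Let $\tau$ be the product of the twists in the cutting curves. Baumslag's lemma ([B]; see also [CCGS]) says that in a free group
$$g_0c_1^ng_1\cdots c_l^ng_l\ne1\quad\text{for large }n,$$
provided the $c_i$ are nontrivial and $c_i$ does not commute with $g_ic_{i+1}g_i^{-1}$. Apply this to normal forms for our decomposition. The hypothesis holds because $\rho_0$ is injective on each piece. So for each $g\neq1$ we have $\rho_0\tau^n(g)\ne1$ for large $n$.

Any two epimorphisms $\pi_1H\to F_2$ differ by automorphisms of the source and target [GK]. So we may assume $\rho_0=\rho h_0$ for an automorphism $h_0$. Take $h=h_0\tau^nh_0^{-1}$ with $n$ large. ∎

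First compose the gluing at $H_6$ with a high power of a pseudo-Anosov map in the Torelli group, so that $\omega_6^+$ and $\omega_7^-$ fill $H_6$. By Lemma 3, no essential loop in $H_6$ is then homotopic both into $H_5$ through $C_6$ and into $H_7$ through $C_7$.

*Then $M$ is hyperbolic, whatever the other gluings are.* To see this, consider the Bass–Serre tree of its decomposition into blocks. By malnormality, a path fixed by a nontrivial element crosses each block from one side to the other. It cannot cross all of $C_6\cup C_7$, so its length is bounded. Any $\mathbb Z^2$ would therefore fix a vertex, contrary to Lemma 3. So $M$ is aspherical and $\pi_1M$ contains no $\mathbb Z^2$. By geometrisation, $M$ is hyperbolic.

The same argument applies to the double of $B=C_6\cup C_7$. So $B$ is hyperbolic with totally geodesic boundary, and $\pi_1B$ is hyperbolic relative to $\pi_1H_5$ and $\pi_1H_7$. Osin's filling theorem [O, Theorem 1.1] gives a finite set $\mathcal F\subset\pi_1H_5\setminus1$ with the following property. If $Z\trianglelefteq\pi_1H_5$ misses $\mathcal F$, then $\pi_1H_5/Z$ and $\pi_1H_7$ inject into $\pi_1B/\langle\!\langle Z\rangle\!\rangle$.

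The map $\pi_1H_5\to Q_5$ has nonabelian image, because $\dim W_5=2$. Use Lemma 4 to adjust the gluing at $H_5$ so that the kernel $Z$ of this map misses $\mathcal F$. This completes the construction of $M$. We have amalgamated products
$$Q_7=Q_5*_{\pi_1H_5/Z}\big(\pi_1B/\langle\!\langle Z\rangle\!\rangle\big),\qquad Q_n=Q_7*_{\pi_1H_7}\pi_1Y_{[7,n]}\quad(n\geq7).$$
In particular, $\pi_1Y_{[7,n]}$ injects into $Q_n$.

**Proposition 5.** *For every positive multiple $n$ of $7$ there is a homomorphism $\theta_n:\pi_1Y\to Q_n$ that is injective on $\pi_1Y_{[7,n]}$ and kills all loops in $Y_{(-\infty,0]}$ and $Y_{[2n,\infty)}$. Its image contains $x_5$ and $x_6$.*

*Proof.* Extend $\varepsilon$ by zero to $Y_{(-\infty,4]}$. With the natural map on $\pi_1Y_{[4,n]}$, this defines $\pi_1Y_{(-\infty,n]}\to Q_n$. Precompose with the map that folds $Y$ along the mirror $H_n$. ∎

## 6. The groups $Q_n$ satisfy the criterion

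**Proposition 6.** *The presentation (4) satisfies the hypotheses of Proposition 2.*

*Proof.* Let $\mathcal O_k=\mathbb C[H_1(Q_k;\mathbb Z)]$, the coordinate ring of the character torus of $Q_k$. Let $\mathbb F_k$ be its fraction field. When $k\ge6$ is fixed, write $y$ for the monomial of $x_k$, and write $b,c,d$ both for $b_k,c_k,d_k$ and for their monomials. Thus $\mathcal O_k=\mathcal O_{k-1}[y^{\pm1}]$.

For a cocycle $\delta$, formula (1) gives $\delta(r_k)=\Delta_k\delta(x_k)+P_k(\delta)$, where
$$\Delta_k=(1-b)y^2+(1-bc)y+(1-bc^2),$$
$$P_k(\delta)=y^3\delta(b)+b(y^2+cy)\delta(c)+bc^2\delta(d).$$
By (5), the six monomials of $\Delta_k$ are distinct. This proves (a). We prove (b) in four steps.

**Step 1: $\Delta_k$ is prime in $\mathcal O_k$.** Its coefficients are coprime by (5). Let $u,v$ be the differentials of $b,c$ at the trivial character; they are independent. The lowest-order term of the discriminant there is
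$$(u+v)^2-4u(u+2v)=v^2-6uv-3u^2.$$
This form has rank two, so the discriminant is not a square. Hence $\Delta_k$ is irreducible.

Note also that the differential of $\Delta_k$ at the trivial character is $-3\lambda_k\ne0$.

**Step 2: if $\delta:Q_{k-1}\to\mathbb F_{k-1}$ is a cocycle and $\Delta_k$ divides $P_k(\delta)$, then $\delta$ is a coboundary on $\pi_1R_k^-$.** Coboundaries extend to $Q_k$, so they satisfy the divisibility condition. As $d\ne1$, we may subtract one and assume $\delta(d)=0$. Divisibility then means
$$\big(\delta(b),\ b\delta(c),\ bc\delta(c)\big)=\kappa\,(1-b,\ 1-bc,\ 1-bc^2)$$
for some $\kappa\in\mathbb F_{k-1}$. The last two coordinates give $\kappa(c-1)=0$. So $\delta(b)=\delta(c)=0$.

**Step 3: a sequence of cocycles.** Define cocycles $\delta_k:Q_k\to\mathcal O_k$ by $\delta_5(e)=0$, $\delta_5(x_5)=1$, and
$$\delta_k=\Delta_k\delta_{k-1}\text{ on the earlier generators},\qquad\delta_k(x_k)=-P_k(\delta_{k-1}).$$
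We show by induction that
$$\Delta_k\nmid P_k(\delta_{k-1})\qquad(k\ge6).\tag{6}$$
By Step 2, it suffices to show that $\delta_{k-1}$ is nonzero on some commutator in $\pi_1R_k^-$.

Put $j=k-1$. If $j=5$, let $\zeta=\delta_5$ and let $\mathcal V$ be the whole character torus of $Q_5$.

If $j\ge6$, let $\mathcal V=\{\Delta_j=0\}$. Let $\zeta:Q_j\to\mathcal O_j/(\Delta_j)$ be the cocycle that is $1$ on $x_j$ and $0$ on the earlier generators. In the domain $\mathcal O_j/(\Delta_j)$ we have $\delta_j=-P_j(\delta_{j-1})\zeta$, and the scalar is nonzero by induction.

In either case, it suffices to show that $\zeta$ is nonzero on a commutator in $\pi_1R_k^-$. We use
$$\zeta([g,h])=(1-h)\zeta(g)-(1-g)\zeta(h).\tag{7}$$

*Suppose $7\nmid j$.* At the trivial character, $\zeta$ is the class $\xi$ dual to $x_j$, and $\xi|_{H_j}=\pm\nu_j^+$. The variety $\mathcal V$ is smooth there. The restriction of its tangent space to $H_j$ contains a plane through $\nu_j^+$ that is transverse to $\Pi_k^-$. For $j=6$ this is the plane in (3). For the other $j$ it is $\Pi_j^+$, by (2).

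So some tangent vector $a$ satisfies
$$a(b_k)\xi(d_k)-a(d_k)\xi(b_k)\ne0.$$
By (7), this is the derivative of $\zeta([b_k,d_k])$ along $a$. Hence $\zeta([b_k,d_k])\ne0$.

*Suppose $7\mid j$.* Then $H_j$ is a mirror and $R_k^-=R_j^+$. Work in the block $C_j$, with twisted coefficients in the fraction field of $\mathcal O_j/(\Delta_j)$.

The ring $\mathcal O_{j-1}$ embeds in this field. So, by (5), the four curves $b_j,d_j,c_jb_j^{-1},c_jd_j^{-1}$ have nontrivial monodromy. The four annuli of $\partial U$ are therefore acyclic, and
$$H^1(\partial U)=H^1(R^-)\oplus H^1(R^+).$$
Since $U$ is homotopy equivalent to a graph, $H^1(U,\partial U)\cong H_2(U)=0$. So $H^1(U)$ injects into this sum.

The cocycle $\zeta$ is not a coboundary on $U$, because it vanishes on $b_j$ but not on $x_j$. It vanishes on $R^-$. So it is not a coboundary on $R^+$. By (7), with $h$ of nontrivial monodromy, it is nonzero on some commutator in $\pi_1R^+$. This proves (6).

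**Step 4: the minors.** One maximal minor is $\Delta_6\cdots\Delta_n$. Its factors are pairwise nonassociate primes, because each involves a new variable. It remains to show that the Fox matrix has full rank modulo each $\Delta_k$.

Modulo $\Delta_k$, the rows before $r_k$ are independent by triangularity. The column of values of $\delta_{k-1}$, extended by zeros, annihilates those rows. By (6), it does not annihilate the row of $r_k$. The later rows add independent vectors, again by triangularity. ∎

## 7. Proof of Theorem A

Let $N=\pi_1Y$. Choose a finite presentation of $\pi_1M$ with generators $t$ and $S\subset N$, where $t$ generates $\pi_1M/N$. Then $N$ is generated by the elements $s_m=t^mst^{-m}$. There is $w$ such that every relator is conjugate to a word in the $s_m$ with $0\le m\le w$.

Choose $T\in\mathcal D$ close to the identity, with $T(x)>x$ on $(0,1)$. Identify $(0,1)$ smoothly with $\mathbb R$ so that $T(x)=x+1$. In this coordinate, put $I_2=(\frac12,\frac32)$, and $I_i=(0,1)$ for all other $i\ge1$.

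We choose homomorphisms $\kappa_i$ from $N$ to diffeomorphisms that are the identity outside $I_i$, together with some marked elements of $N$.

* For $i=1,2$, compose $\theta_7$ with a homomorphism $Q_7\to\mathbb R$ sending $x_5,x_6$ to rationally independent numbers. Let $\mathbb R$ act by a flow with no fixed point in $I_i$. Mark preimages of $x_5$ and $x_6$.
* Enumerate $N\setminus1$ as $g_3,g_4,\dots$. Some conjugate $g_i'$ of $g_i$ in $\pi_1M$ is carried by some $Y_{[7,n]}$ with $7\mid n$. So $\theta_n(g_i')\ne1$. By Propositions 6, 2 and 1, we can compose $\theta_n$ with an action of $Q_n$ on $I_i$ so that $\kappa_i(g_i')\ne\mathrm{id}$. Mark $g_i'$.

By Proposition 5, there is a finite interval $A_i\subset\mathbb Z$ with $\kappa_i(s_m)=\mathrm{id}$ for $m\notin A_i$. Enlarge it so that the marked elements are words in the $s_m$ with $m\in A_i$. Conjugating these data by powers of $t$, we make the $A_i$ pairwise more than $w+2$ apart. The intervals $A_i$ do not depend on the chosen actions of the groups $Q_n$. So each $\kappa_i$ can still be made arbitrarily small.

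Define
$$\rho(t)=T,\qquad\rho(s)=\prod_{i\ge1}\ \prod_{l\in A_i}T^{-l}\kappa_i(s_l)T^l\quad(s\in S).$$
The factors are supported in disjoint intervals, and there are finitely many for each $i$. Choose the $\kappa_i$ so small that the products converge in $\mathcal D$, in the original coordinate, to elements close to the identity. Then
$$\rho(s_m)=\prod_{i,l}T^{-l}\kappa_i(s_{m+l})T^l.\tag{8}$$
The intervals $I_i-l$, for integers $l\in A_i+[-w,0]$, are pairwise disjoint. So the relators can be checked factor by factor, and $\rho$ is a homomorphism.

By (8), $\rho(s_m)$ agrees with $\kappa_i(s_m)$ on $I_i$ whenever $m\in A_i$. Hence $\rho(g_i')\ne\mathrm{id}$ for all $i\ge3$, and $\ker\rho\cap N=1$. The kernel is then a cyclic normal subgroup of $\pi_1M$, so it is trivial.

On each of $I_1,I_2$, the marked elements generate a dense subgroup of a transitive flow. So a closed invariant set either contains or misses each $T$-translate of $I_1$ and $I_2$. These open intervals cover $\mathbb R$, so the action is minimal.

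A normal subgroup of finite index also acts with dense orbits on each of these intervals, so it too acts minimally. This gives the statement about finite covers. ∎

## 8. Proof of Theorem B

Let $\Gamma=\langle a,t,p,q\mid ata^{-1}=[p,q]t\rangle$, the group of genus two. We first construct an action on $\mathbb R$. As [CCGS] do for germs, we solve the relation for $a$. The additional task is to control both ends of the line.

Let $R_\tau(x)=x+\tau$ and $T=R_1$. Let $\mathcal S$ be the real Schwartz space, and let $\Omega\subset\mathcal S^2$ be the convex open set of pairs with $C^1$ norms less than $1/10$. For $X=(X^1,X^2)\in\Omega$, put
$$p=\mathrm{id}+X^1,\quad q=\mathrm{id}+X^2,\quad f=[p,q]T,$$
$$a=\lim_{n\to\infty}f^nT^{-n},\qquad a_+=\lim_{n\to\infty}f^{-n}T^n.$$
These limits are infinite compositions of translates of $[p,q]^{\pm1}$, and $[p,q]-\mathrm{id}\in\mathcal S$. So they converge to diffeomorphisms conjugating $T$ to $f$. Moreover, $a-\mathrm{id}$ is Schwartz on left half-lines and $a_+-\mathrm{id}$ on right half-lines, continuously in $X$.

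With $t\mapsto T$, we obtain an action $\rho_X$ of $\Gamma$. The Mather invariant $\mu(X)=a_+^{-1}a$ commutes with $T$ and depends continuously on $X$. We want it to be an irrational translation.

**Lemma 7.** *Suppose $X\in\Omega$ vanishes on $[L,\infty)$ and $\mu(X)=R_\tau$. Let $(X',\tau')$ be close to $(X,\tau)$, with $X'$ also vanishing on $[L,\infty)$. Then there is $Z$, compactly supported in $(L,\infty)$, with $\mu(X'+Z)=R_{\tau'}$. We can take $Z\to0$ as $(X',\tau')\to(X,\tau)$.*

*Proof.* We use the Herman–Thurston proof of perfectness. For Diophantine $\omega$, Herman's theorem [H] writes every circle diffeomorphism near $R_\omega$ as $R_\sigma hR_\omega h^{-1}$, with $(\sigma,h)$ near $(0,\mathrm{id})$. Take $\omega$ small. Then every diffeomorphism close enough to the identity equals $R_\sigma[h,R_\omega]$.

In $\mathrm{PSL}_2(\mathbb R)$, the map $(g_1,g_2)\mapsto[g_1,k_1][g_2,k_2]$ is a submersion at $(1,1)$ for suitable $k_1,k_2$ arbitrarily near $1$. So a sufficiently small $R_\sigma$ is a product of two commutators of small elements.

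Fragment the entries of these three commutators into boundedly many small diffeomorphisms supported in arcs of length $1/10$, and expand the commutators. Pairs with disjoint supports contribute nothing. Applying this to $R_{\tau'}\mu(X')^{-1}$ gives
$$R_{\tau'}\mu(X')^{-1}=[p_m,q_m]\cdots[p_1,q_1].$$
Here $m$ is a universal constant, and each pair $p_j,q_j$ is supported in a common arc of length less than $1$. All entries tend to the identity as $(X',\tau')\to(X,\tau)$.

Lift the $j$th pair to one interval in $(L+2j,L+2j+2)$, and add these lifts to $p,q$. Each $f$-orbit passes the intervals in order. So $\mu$ is multiplied on the left by the displayed product. ∎

Let $\mathcal E\subset\mathcal S$ consist of the functions that extend holomorphically to the strip $|\mathrm{Im}\,z|<1$ with
$$\|E\|_L=\sup_{\mathrm{Re}\,z\le L}e^{|\mathrm{Re}\,z|}|E(z)|<\infty\quad\text{for all }L.$$
Let $G_\sigma(x)=(\pi\sigma)^{-1/2}e^{-x^2/\sigma}$. If $h\in\mathcal S$ is supported in $[L+2,\infty)$, then $G_\sigma*h\in\mathcal E$. As $\sigma\to0$,
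$$G_\sigma*h\to h\text{ in }\mathcal S,\qquad\|G_\sigma*h\|_L\to0.\tag{9}$$
The second limit holds because $\mathrm{Re}\,(z-u)^2\ge\frac34(u-\mathrm{Re}\,z)^2$ on the relevant region.

For $X\in\mathcal E^2\cap\Omega$, the action $\rho_X$ is real-analytic. Indeed, $f^nT^{-n}$ converges uniformly on a far-left half-strip, and the relation $aT=fa$ propagates analyticity to all of $\mathbb R$. The same argument gives analytic dependence on the parameter along any segment in $\mathcal E^2\cap\Omega$.

**Lemma 8.** *For each $g\in\Gamma\setminus1$ there is $E^*\in\mathcal E^2\cap\Omega$ with $\rho_{E^*}(g)\ne\mathrm{id}$.*

*Proof.* If $g$ has nonzero exponent sum in $t$, take $E^*=0$.

Otherwise write $a_n=t^{-n}at^n$, and similarly $p_n,q_n$. The relation gives $a_n=[p_n,q_n]a_{n-1}$. So a conjugate of $g$ is a nontrivial word in $a_0,p_1,q_1,\dots,p_m,q_m$. Substituting $a_0=[p_0,q_0]$ gives a nontrivial element of the free group on $p_0,q_0,\dots,p_m,q_m$. By Proposition 1, it acts nontrivially for some small compactly supported diffeomorphisms $p_n,q_n$ of $(0,1)$.

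Let $p,q$ be the translates of $p_n,q_n$ on $(n,n+1)$ for $0\le n\le m$, and the identity elsewhere. Then $a$ is the identity on $(-\infty,0]$ and equals $[p_0,q_0]$ on $[0,1]$. So $g$ acts nontrivially. Now approximate using (9). ∎

**The construction.** Enumerate $\Gamma\setminus1$ as $g_1,g_2,\dots$. By Lemma 7, there is an arbitrarily small $X_0$, compactly supported in $(2,\infty)$, with $\mu(X_0)=R_\tau$ for a small irrational $\tau$. Put $E_0=0$. We construct $X_k\in\Omega$ and $E_k\in\mathcal E^2$ such that:

* $X_k$ vanishes near $+\infty$ and equals $E_k$ on $(-\infty,k+2]$;
* $\mu(X_k)=R_\tau$;
* $\rho_{X_k}(g_k)\ne\mathrm{id}$ for $k\ge1$.

Given $X_k$ and $E_k$, choose $L\ge k+3$ beyond the support of $X_k$. Fix a cutoff $\chi$ equal to $1$ on $(-\infty,L]$ and to $0$ on $[L+1,\infty)$. Take $E^*$ from Lemma 8 for $g_{k+1}$, and put
$$E_{k+1}=(1-s)\big(E_k+G_\sigma*(X_k-E_k)\big)+sE^*$$
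with $\sigma$ small. By analyticity in $s$, there are arbitrarily small $s>0$ with $\rho_{E_{k+1}}(g_{k+1})\ne\mathrm{id}$. This diffeomorphism is analytic, so it is nontrivial on every left half-line.

By (9), $\chi E_{k+1}$ is close to $X_k$. Use Lemma 7 to correct it on $(L+1,\infty)$, obtaining $X_{k+1}$ with $\mu(X_{k+1})=R_\tau$. The actions of $X_{k+1}$ and $E_{k+1}$ have the same germs at $-\infty$. So all three properties hold.

At each step, $\|E_{k+1}-E_k\|_k$ and the $\mathcal S$-distance from $X_{k+1}$ to $X_k$ can be made as small as we wish. Each condition $\rho_X(g_k)\ne\mathrm{id}$ is open in $X$. So we can make $X_k$ converge to an arbitrarily small $X\in\mathcal E^2\cap\Omega$ for which $\rho_X$ is faithful and $\mu(X)=R_\tau$.

**Minimality.** Since $a=a_+R_\tau$, we have $T^{-n}aT^n\to R_\tau$ pointwise. A closed invariant set is therefore invariant under $R_{\pm1}$ and $R_{\pm\tau}$, so it is empty or all of $\mathbb R$. Using powers of $a$ and $T$, the same holds for every finite-index subgroup. This covers all genera at least $2$.

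**Compactification.** Conjugate by the analytic diffeomorphism
$$\Psi:(0,1)\to\mathbb R,\qquad\Psi(y)=A\big(e^{1/(1-y)}-e^{1/y}\big),\qquad A>0.$$
Put $\Phi=\Psi^{-1}$ and $x=\Psi(y)$. Let $\tilde O$ denote a bound as $|x|\to\infty$, up to powers of $\log|x|$. For $k\ge1$,
$$\Psi^{(k)}(y)=\tilde O(|x|),\qquad\Phi^{(k)}(x)=\tilde O(|x|^{-k}).$$
Each generator has the form $\mathrm{id}+u$, with $u$ bounded and $u'\in\mathcal S$. Its conjugate is $\mathrm{id}+F\circ\Psi$, where
$$F(x)=u(x)\int_0^1\Phi'(x+su(x))\,ds.$$
For all $k\ge0$ we get $F^{(k)}=\tilde O(|x|^{-k-1})$, and hence $(F\circ\Psi)^{(k)}=\tilde O(|x|^{-1})$. So the conjugate lies in $\mathcal D$.

The conjugate of $T$ is the time-$1/A$ map of a fixed smooth flow, so it is close to the identity for large $A$. With $A$ fixed, the same estimates make the conjugates of $a,p,q$ close to the identity when $X$ and $\tau$ are small. ∎
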